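\documentclass{amsart}
\usepackage{amssymb,mathtools,stmaryrd}
\usepackage[margin=1.3in]{geometry}
\usepackage[shortlabels]{enumitem}
\usepackage{hyperref}

\newcommand{\E}{\mathbf{E}}
\renewcommand{\P}{\mathbf{P}}
\newcommand{\1}{\mathbf{1}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\s}{\mathfrak{s}}
\newcommand{\Lf}{\mathcal{L}}
\newcommand{\Rt}{\mathcal{R}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\mk}{\mathsf{m}}
\newcommand{\cc}{\mathbf{c}}
\newcommand{\drive}{\sigma^{\mathsf{drive}}}
\DeclareMathOperator{\Var}{Var}
\DeclarePairedDelimiter\abs{\lvert}{\rvert}
\DeclarePairedDelimiter\ii{\llbracket}{\rrbracket}
\newcommand{\tv}[1]{\lVert #1\rVert_{\mathrm{TV}}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\numberwithin{equation}{section}

\begin{document}

\title{The cutoff profile of activated random walk on an interval}
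\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We find the total-variation limit profile of driven-dissipative activated random walk on an interval of length $n$, at every sleep rate. With uniform or central driving, the chain mixes in a window of order $\sqrt n$ that opens at $n$ times the critical density. The profile is a folded Gaussian for central driving. For uniform driving, and for a general class of i.i.d.\ drivings, it is the tail of the maximum of an explicit Gaussian process.
\end{abstract}
\maketitle

\section{Introduction}

Self-organized criticality is the tendency of slowly driven, dissipative systems to settle in a critical state without being tuned \cite{BTW87}. Among its mathematical models, \emph{activated random walk} (ARW) stands out for how quickly it forgets its initial state. In this paper we describe exactly how the forgetting takes place in dimension one.

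The particles of ARW are either active or asleep. An active particle jumps to a uniformly chosen neighbor at rate $1$, and it falls asleep at rate $\lambda\in(0,\infty)$ while it has its site to itself. A sleeping particle waits until another particle arrives and wakes it. We work on $\ii{1,n}=[1,n]\cap\ZZ$, with sinks at $0$ and $n+1$. The \emph{driven-dissipative chain} $(\sigma_t)$ passes from $\sigma_{t-1}$ to $\sigma_t$ by adding an active particle at a site $u_t$ and running the dynamics until no active particle remains. The driving is \emph{uniform} if the $u_t$ are independent and uniform on $\ii{1,n}$, and \emph{central} if $u_t=\lceil n/2\rceil$. The stationary distribution $\pi$ is the same for every driving \cite{LL24}. Put
\[
 d_n(t)=\sup_{\sigma_0}\tv{\P(\sigma_t\in\cdot)-\pi},
\]
where $\sigma_0$ ranges over all configurations, stable or not. Let $d_n^\varnothing(t)$ be the distance when $\sigma_0$ is empty, and let $\rho=\rho_{\mathtt{FE}}(\lambda)>0$ be the critical density of fixed-energy ARW on $\ZZ$.

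Hoffman, Johnson, Junge, and Meisel \cite[Theorem~1.1]{HJJM25} proved that under either driving, $d_n$ falls from nearly $1$ to nearly $0$ at time $\rho n+o(n)$. We identify the order of the error term and the shape of the fall.

\begin{thm}\label{thm:main}
Fix $\lambda\in(0,\infty)$ and $a\in\mathbb R$, and let $t=\lfloor\rho n+a\sqrt n\rfloor$. With central driving,
\[
 \lim_{n\to\infty}d_n(t)=\P\Bigl(\sqrt{\rho/3}\,\abs{\mathcal N}>a\Bigr),
\]
where $\mathcal N$ is standard normal. With uniform driving,
\[
 \lim_{n\to\infty}d_n(t)=\P\biggl(2\sqrt\rho\sup_{0<\xi<1}\Bigl(\frac1\xi\int_0^\xi\beta(z)\,dz-\frac1{1-\xi}\int_\xi^1\beta(z)\,dz\Bigr)>a\biggr),
\]
where $\beta$ is a standard Brownian bridge. The same limits hold for $d_n^\varnothing(t)$.
\end{thm}

Thus the cutoff window has order exactly $\sqrt n$. With central driving, for instance,
\[
 t_{\mathtt{mix}}(\epsilon):=\min\{t\colon d_n(t)\le\epsilon\}=\rho n+\Phi^{-1}(1-\epsilon/2)\sqrt{\rho n/3}+o(\sqrt n),
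\]
where $\Phi$ is the standard normal distribution function. Both profiles equal $1$ for $a\le0$, and both depend on the sleep rate only through $\rho$.

Theorem~\ref{thm:main} is a case of a result for general driving. Let $U_1,U_2,\ldots$ be i.i.d.\ in $(0,1)$ with distribution function $F$, and let $u_t=\lceil nU_t\rceil$. Our only assumption is that for some constant $C$,
\begin{equation}\label{eq:edge}
 \P\bigl(\min(U_1,1-U_1)\le\delta\bigr)\le C\delta\qquad\text{for all $\delta>0$.}
\end{equation}
Let $h(\xi,z)=\min\bigl(\frac z\xi,\frac{1-z}{1-\xi}\bigr)$, with $h(0,z)=1-z$ and $h(1,z)=z$. The function $\varphi(\xi)=2\E h(\xi,U_1)$ is continuous and positive on $[0,1]$. Define
\[
 \tau=\frac{\rho}{\min\varphi},\qquad \K=\{\xi\in[0,1]\colon\tau\varphi(\xi)=\rho\},\qquad \kappa(\xi)=\xi(1-\xi)\bigl(\tau\varphi(\xi)-\rho\bigr).
\]
With $B$ a Brownian motion independent of $\beta$, set
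\[
 \Xi(\xi)=2\int_0^1\partial_zh(\xi,z)\Bigl(\sqrt\tau\,\beta(F(z))\,dz+\sqrt{\kappa(z)}\,dB(z)\Bigr).
\]

\begin{thm}\label{thm:general}
Assume \eqref{eq:edge}. For every $\lambda\in(0,\infty)$ and $a\in\mathbb R$, with $t=\lfloor\tau n+a\sqrt n\rfloor$,
\[
 \lim_{n\to\infty}d_n(t)=\lim_{n\to\infty}d_n^\varnothing(t)=\P\Bigl(\max_{\xi\in\K}\Xi(\xi)>a\rho/\tau\Bigr).
\]
\end{thm}

The set $\K$ marks the places that activity reaches last. The first term of $\Xi$ is the noise of the driving, and the second is the noise of the jumps.

\subsection{Prior results}

Levine and Liang \cite{LL24} showed how to sample $\pi$ exactly, bounded the mixing time by the fill time of internal DLA, and conjectured cutoff at the critical density. Bristiel and Salez \cite{BS22} showed that the fill time determines the separation distance, and they estimated the corresponding window. That time does not depend on $\lambda$, so it cannot locate the total-variation cutoff. The proof of the conjecture on the interval in \cite{HJJM25} has two ingredients, and we use both. One is that the chain is mixed once every site is very likely to be visited. The other is \emph{layer percolation}, which Hoffman, Johnson, and Junge \cite{HJJ24} introduced to prove that $\pi$ has limiting density $\rho$. Forien \cite{For25} gave a second proof of that fact by superadditivity.

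Johnson, Junge, and Meisel \cite{JJM26} recently showed that $\pi$ has density near $\rho$ on subintervals and that the chain remixes from stationarity in $o(n)$ steps. All of these results count particles to within $o(n)$. For the profile we must count them to within $o(\sqrt n)$.

\subsection{Methods of our proof}

Write $\eta(I)$ for the number of particles of a configuration $\eta$ in $I$. An event holds \emph{with overwhelming probability} (w.o.p.) if its failure probability decays faster than every power of $n$. The input we need about $\pi$ is the following.

\begin{thm}\label{thm:rigid}
Let $A\ge1$ and $\eta\sim\pi$. Then w.o.p., every interval $I\subseteq\ii{1,n}$ satisfies
\[
 \abs[\big]{\eta(I)-\rho\abs I}\le\sqrt n\,(\log n)^{-A}.
\]
\end{thm}

This is a form of the hyperuniformity predicted in \cite[Conjecture~26]{LS24}. The true fluctuations should be much smaller (see \cite[Section~1.4]{JJM26}), and we prove only what the profile requires.

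To deduce Theorem~\ref{thm:general}, we couple the chain started empty with a stationary chain, in the spirit of coupling from the past \cite{PW96}. Up to $o(\sqrt n)$, mass balance expresses a normalized odometer of the stationary chain as a sum $\Theta(x)$ of independent variables. If $\Theta$ is positive everywhere, the two chains agree. If it is negative somewhere, the chain started empty lacks on the order of $\sqrt n$ particles, and Theorem~\ref{thm:rigid} detects the shortage.

We prove Theorem~\ref{thm:rigid} by induction on scales in layer percolation. Suppose that the top row fluctuates by $\sqrt{vm}$ over $m$ steps, for $m<n$. Its Doob martingale is then much less likely than a Gaussian to drop by a large multiple of $\sqrt{vm}$ in $m$ steps, because many disjoint routes would have to fail together. On the other hand, a martingale with small jumps looks Brownian at most scales. The two facts are compatible only if the variance per step is much smaller than $v$.

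Several ideas here come from first-passage percolation: the martingale method and the asymmetry of the two tails \cite{Kes86,Kes93}, and the control of means by concentration \cite{Ale97}. Multiscale proofs of subdiffusive fluctuations for rotationally invariant models are due to Basu, Sidoravicius, and Sly \cite{BSS26} and to Armstrong and Bou-Rabee \cite{AB26}. The latter also induct on concentration at a prescribed scale.

\subsection{Organization}

Section~\ref{sec:sitewise} sets up the sitewise construction and lists the results that we quote. Section~\ref{sec:profile} proves Theorems~\ref{thm:main} and~\ref{thm:general} assuming Theorem~\ref{thm:rigid}. Section~\ref{sec:layer} reduces Theorem~\ref{thm:rigid} to a concentration estimate, which is proved in Section~\ref{sec:conc}.

\section{The sitewise construction}\label{sec:sitewise}

We follow \cite[Section~2.2]{Rol20}. Each site has a stack of i.i.d.\ instructions, equal to \texttt{sleep} with probability $\lambda/(1+\lambda)$ and otherwise to \texttt{left} or \texttt{right} with equal probability. Configurations are ordered sitewise by $0<\s<1<2<\cdots$, where $\s$ denotes a sleeping particle. We use three standard facts freely. The result of a stabilization does not depend on the order of the topplings. A legal toppling sequence remains legal for a larger configuration and leads to a larger result. And the instructions left unused by a toppling procedure are again i.i.d.

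Our odometers count only jumps. Let $\Lf_x(k)$ and $\Rt_x(k)$ be the numbers of \texttt{left} and \texttt{right} instructions among the first $k$ jump instructions at $x$. For $k\ge0$, the \emph{mark} $\mk_x(k)$ is the indicator that a \texttt{sleep} instruction comes after exactly $k$ jump instructions. The marks are i.i.d.\ and independent of the jumps. Given a configuration $\sigma$ of active particles on an interval $I$, call $f\colon I\to\{0,1,\ldots\}$ \emph{stable} if
\begin{equation}\label{eq:stable}
 \sigma(x)+\Rt_{x-1}(f(x-1))+\Lf_{x+1}(f(x+1))-f(x)\le\mk_x(f(x))\qquad\text{for all $x\in I$,}
\end{equation}
where terms from outside $I$ are omitted. The left side is allowed to be negative.

\begin{lemma}[Least-action principle]\label{lem:lap}
The odometer that stabilizes $\sigma$ is the pointwise smallest stable function.
\end{lemma}

\begin{proof}
It is stable, since the left side of \eqref{eq:stable} is then the final number of particles at $x$. A site that has made $k$ jumps makes another only while it holds more than $\mk_x(k)$ particles. At the first moment that the running odometer was about to exceed a stable $f$, this would contradict \eqref{eq:stable}.
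\end{proof}

We quote three results about ARW on $\ii{1,n}$.
\begin{enumerate}[(Q1)]
\item Stabilizing a configuration that has an active particle at every site yields a sample from $\pi$ \cite[Theorem~2.1]{LL24}.
\item If $\eta\sim\pi$, then $\eta(\ii{1,n})/n\to\rho$ in probability \cite{HJJ24}.
\item If $p$ is the probability that some site is never toppled in the stabilization of a configuration $\sigma$, then the law of the stabilized configuration is within $n^3p+Ce^{-cn}$ of $\pi$ in total variation \cite[Theorem~1.2 with $m=n^3$]{HJJM25}.
\end{enumerate}

\section{The profile, assuming Theorem~\ref{thm:rigid}}\label{sec:profile}

Constants in this section may depend on $\lambda$, $F$, and $a$. Let $N=n+1$ and $L=\log n$, and let $\drive_t=\delta_{u_1}+\cdots+\delta_{u_t}$. For $x\in\ii{1,n}$, put
\[
 h_x(y)=h(x/N,y/N),\qquad g_x=x(N-x)/N,\qquad\varphi_x=\varphi(x/N).
\]
Write $\langle\sigma,h_x\rangle$ for the sum of $h_x$ over the particles of $\sigma$. The function $h_x$ is a mixture of indicators of intervals, and its sum is $N/2$. So Theorem~\ref{thm:rigid} gives
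\begin{equation}\label{eq:tent}
 \max_x\abs[\big]{2\langle\eta,h_x\rangle-\rho N}\le2\sqrt n/L\qquad\text{w.o.p.\ for $\eta\sim\pi$.}
\end{equation}

Let $\nabla h_x(y)=h_x(y+1)-h_x(y-1)$, and for an odometer $f$ let
\[
 M_f(x)=\sum_{y=1}^n\nabla h_x(y)\bigl(\Rt_y(f(y))-\Lf_y(f(y))\bigr).
\]
A jump from $y$ to $y\pm1$ changes $2\langle\sigma,h_x\rangle$ by $\pm\nabla h_x(y)-\1\{y=x\}/g_x$. Hence if $f$ takes $\sigma$ to $\eta$, then
\begin{equation}\label{eq:balance}
 f(x)/g_x=2\langle\sigma,h_x\rangle-2\langle\eta,h_x\rangle+M_f(x).
\end{equation}

\begin{lemma}\label{lem:noise}
Reveal the driving and the marks. Then reveal jump instructions one by one, each time the next one in an adaptively chosen stack. Let $f\le f'$ count the instructions revealed at two stopping times, and let $b\ge1$ be deterministic. Then w.o.p., if $f'-f\le bg$ everywhere, we have $\max_x\abs{M_{f'}(x)-M_f(x)}\le L\sqrt b$.
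\end{lemma}

\begin{proof}
The difference is a sum of fair signs with predictable coefficients. When $f'-f\le bg$, the squared coefficients sum to at most $b\sum_y\nabla h_x(y)^2g_y\le5b$. Apply the Azuma--Hoeffding inequality.
\end{proof}

We also need to control the driving. Since $\abs{u_i/N-U_i}\le1/N$,
\[
 \abs{h_x(u_i)-h(x/N,U_i)}\le\frac{\1\{NU_i\le x+1\}}{x}+\frac{\1\{NU_i\ge x-1\}}{N-x}.
\]
By \eqref{eq:edge} and the Chernoff and Hoeffding bounds, w.o.p.\ for all $x$ and all $t'\le t\le2\tau n$,
\begin{equation}\label{eq:drive}
\begin{split}
 2\sum_{t'<i\le t}h_x(u_i)&=2\sum_{t'<i\le t}h(x/N,U_i)+O(L^2)\\
 &=(t-t')\varphi_x+O\bigl(L\sqrt{t-t'}+L^2\bigr).
\end{split}
\end{equation}

\subsection{The coupling}

Let $\1$ denote one active particle per site. Walk these $n$ particles to the sink one after another, ignoring the marks, and let $f^0$ be the resulting odometer. Then stabilize $\drive_t$ with the remaining instructions. Call the result $\sigma_t$, and let $f_t\ge f^0$ be the total odometer. Also stabilize $\1+\drive_t$ with the original stacks, and call the result $\sigma_t^*$ and the odometer $f_t^*$. Then $(\sigma_t)$ is the chain started empty, and $(\sigma_t^*)$ is stationary by (Q1).

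The function $f_t$ is stable for $\1+\drive_t$, so $f_t^*\le f_t$. If $f_t^*\ge f^0$, then $f_t^*-f^0$ is stable for $\drive_t$ in the remaining stacks, which gives the opposite inequality. Thus
\begin{equation}\label{eq:coalesce}
 f_t^*\ge f^0\quad\Longrightarrow\quad f_t=f_t^*\text{ and }\sigma_t=\sigma_t^*.
\end{equation}
Define
\begin{gather*}
 e_x=n(\tau\varphi_x-\rho)\ge0,\qquad\bar f(x)=f^0(x)+\bigl\lceil g_x(e_x+3n^{0.6})\bigr\rceil,\\
 \Theta_t(x)=2\langle\drive_t,h_x\rangle-\rho N+M_{\bar f}(x)-M_{f^0}(x).
\end{gather*}

\begin{lemma}\label{lem:theta}
W.o.p., for all $x$ and all $t$ with $\abs{t-\tau n}\le n^{0.6}$,
\begin{align}
 (f_t^*(x)-f^0(x))/g_x&=\Theta_t(x)+O(\sqrt n/L),\label{eq:theta1}\\
 2\langle\sigma_t,h_x\rangle-\rho N&\le\Theta_t(x)+O(\sqrt n/L).\label{eq:theta2}
\end{align}
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:lap}, $f_t(y)$ is at most the number of jumps from $y$ when all $n+t$ particles are walked to the sink. Each walk contributes at most a geometric variable with mean $2g_y$. So $f_t\le nL^3g$ w.o.p., and Lemma~\ref{lem:noise} bounds $\abs{M_{f^0}}$ and $\abs{M_{f_t^*}}$ by $L^3\sqrt n$. By \eqref{eq:balance},
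\begin{equation}\label{eq:balance2}
 (f_t^*(x)-f^0(x))/g_x=2\langle\drive_t,h_x\rangle-2\langle\sigma_t^*,h_x\rangle+M_{f_t^*}(x)-M_{f^0}(x).
\end{equation}
By \eqref{eq:tent} and \eqref{eq:drive}, this equals $e_x+(t-\tau n)\varphi_x+O(L^3\sqrt n)$ w.o.p. Since $\rho/\tau\le\varphi\le2$, it is positive at $t^+=\lfloor\tau n+n^{0.6}\rfloor$. Using \eqref{eq:coalesce}, we get w.o.p.
\[
 f_t^*\le f_t\le f_{t^+}=f_{t^+}^*\le\bar f\le f_t^*+7n^{0.6}g.
\]
Reveal the jumps needed to compute $f_t^*$, then any others needed to compute $f^0$ and $f_t$, and then any others below $\bar f$. By Lemma~\ref{lem:noise}, $M_{f_t^*}$ and $M_{f_t}$ are both within $n^{0.4}$ of $M_{\bar f}$ w.o.p. Now \eqref{eq:theta1} follows from \eqref{eq:balance2} and \eqref{eq:tent}. The identity \eqref{eq:balance2} also holds for $f_t$ and $\sigma_t$, and then its left side is nonnegative. This gives \eqref{eq:theta2}.
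\end{proof}

\begin{lemma}\label{lem:clt}
For $t=\lfloor\tau n+a\sqrt n\rfloor$, the variable $n^{-1/2}\min_x\Theta_t(x)$ converges in law to $a\rho/\tau-\max_\K\Xi$. The limit has no atoms.
\end{lemma}

\begin{proof}
Let $F_t$ be the empirical distribution function of $U_1,\ldots,U_t$. By \eqref{eq:drive} and integration by parts, w.o.p.\ $\Theta_t(x)=e_x+\sqrt n\,(a\varphi_x+\Xi_n(x/N))+O(L^2)$, where
\[
 \sqrt n\,\Xi_n(x/N)=-2t\int_0^1(F_t-F)(z)\,\partial_zh(x/N,z)\,dz+\sum_y\nabla h_x(y)S_y.
\]
Here $S_y$ is a sum of $\bar f(y)-f^0(y)=n^2\kappa(y/N)+O(n^{1.6})$ fair signs. This number is deterministic, and the $S_y$ are independent of each other and of the driving.

Since $\int\abs{\partial_zh}\,dz\le2$, Donsker's theorem for $F_t$ shows that the first term of $\Xi_n$ converges in law to that of $\Xi$, uniformly on $[0,1]$. By the invariance principle, the process $n^{-3/2}\sum_{y\le zN}S_y$ converges to $\int_0^z\sqrt\kappa\,dB$. Hence the second term of $\Xi_n$ converges to that of $\Xi$, uniformly on compact subsets of $(0,1)$.

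Suppose that $0\in\K$. By \eqref{eq:edge} we have $\abs{\varphi(\xi)-\varphi(0)}\le C\xi$, so $\Var S_y\le Cy(y+n^{0.6})$. Doob's inequality on dyadic ranges of $x$ gives
\[
 \E\max_{x\le\delta N}\Bigl(\sum_{y\le x}\nabla h_x(y)S_y\Bigr)^2\le C(\delta n+n^{0.6}L)\qquad\text{for $\delta\le1/2$.}
\]
Therefore the uniform convergence extends to a neighborhood of $0$, and $\Xi$ is continuous there. The same holds at $1$ if $1\in\K$.

So $\Xi_n\to\Xi$ in law, uniformly on a neighborhood of $\K$. Outside any fixed neighborhood of $\K$ we have $e_x\ge cn$, while $\max\abs{\Xi_n}=O(L)$ w.o.p.\ by Hoeffding's inequality. If $x/N$ is within $1/N$ of $\K$, then $e_x=O(1)$. It follows that $n^{-1/2}\min\Theta_t\to a\rho/\tau+\min_\K\Xi$, and $\Xi$ is symmetric in law.

If $\kappa\not\equiv0$, then $\Var\Xi(\xi)>0$ for all $\xi$. If $\kappa\equiv0$, then $\E[\min(\xi,U_1)-\xi U_1]$ is proportional to $\xi(1-\xi)$, so $U_1$ is uniform and $\Var\Xi(\xi)=\rho/3$. The maximum over a compact set of a continuous Gaussian process with positive variances has no atoms \cite{Ylv68}.
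\end{proof}

\subsection{Proofs of the main theorems}

\begin{proof}[Proof of Theorem~\ref{thm:general}]
Let $P(a)$ be the claimed limit, which is continuous by Lemma~\ref{lem:clt}. Fix $\epsilon>0$. By \eqref{eq:coalesce} and \eqref{eq:theta1},
\[
 d_n^\varnothing(t)\le\P\bigl(\min\Theta_t\le\epsilon\sqrt n\bigr)+o(1).
\]
The set $\{\eta\colon\min_x2\langle\eta,h_x\rangle\le\rho N-\epsilon\sqrt n/2\}$ has $\pi$-measure $o(1)$ by \eqref{eq:tent}. So \eqref{eq:theta2} gives
\[
 d_n^\varnothing(t)\ge\P\bigl(\min\Theta_t\le-\epsilon\sqrt n\bigr)-o(1).
\]
By Lemma~\ref{lem:clt}, $d_n^\varnothing(t)\to P(a)$.

It remains to bound $d_n(t)$ from above. Let $t'=\lfloor\tau n+(a-\epsilon)\sqrt n\rfloor$ and $\zeta=\drive_t-\drive_{t'}$. Call a pair $(\eta,\zeta)$ \emph{good} if the stabilization of $\eta+\zeta$ topples every site with probability at least $1-n^{-4}$. By \eqref{eq:drive} and \eqref{eq:theta1}, w.o.p.\ $f_t^*>f_{t'}^*$ everywhere. So $(\sigma_{t'}^*,\zeta)$ is good with probability $1-o(1)$. Since $\zeta$ is independent of both chains at time $t'$, the pair $(\sigma_{t'},\zeta)$ is good with probability at least $1-d_n^\varnothing(t')-o(1)$.

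Now take any initial configuration $\sigma_0$. To stabilize $\sigma_0+\drive_t$, first perform the topplings that stabilize $\drive_{t'}$ alone. They are legal, and they leave a configuration at least as large as $\eta+\zeta$, where $(\eta,\zeta)$ has the law of $(\sigma_{t'},\zeta)$. If this pair is good, then by monotonicity and (Q3) the conditional law of the final configuration is within $o(1)$ of $\pi$, uniformly in $\sigma_0$. Hence $\limsup d_n(t)\le P(a-\epsilon)$. Let $\epsilon\to0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
If $U_1$ is uniform, then $\varphi\equiv1$, $\tau=\rho$, $\K=[0,1]$, and $\kappa\equiv0$. If $U_1=1/2$, then $\varphi(\xi)=1/\max(\xi,1-\xi)$, so $\tau=\rho$, $\K=\{0,1\}$, and $\kappa(\xi)=\rho\min(\xi,1-\xi)^2$. In this case $\beta\circ F\equiv0$, and $\Xi(0)=-\Xi(1)$ has variance $4\int\kappa=\rho/3$.
\end{proof}

\section{Layer percolation}\label{sec:layer}

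We use a version of the process of \cite{HJJ24} in which paths may move downward freely. Give every site a two-sided stack. The jump instruction with index $0$ is \texttt{left}, and all other jumps and all marks are independent with their usual laws. Extend $\Lf_x$ and $\Rt_x$ to $\ZZ$ through their increments. Let $\iota_x(l)=\min\{k\colon\Lf_x(k)=l\}$ and $G_x(l)=\Rt_x(\iota_x(l))$. Then $G_x$ is a two-sided random walk with geometric increments of mean $1$, and the stack seen from $\iota_x(l)$ has the same law for all $l$.

Fix a \emph{background} $\sigma\colon\ZZ\to\{0,1\}$. A \emph{cell} is a pair $(r,s)\in\ZZ^2$, with \emph{column} $r$ and \emph{row} $s$. The cell $(r,s)$ at step $x-1$ \emph{leads to} $(r',s')$ at step $x$ if there is a \emph{witness} $k\in\ZZ$ with
\begin{equation}\label{eq:step}
 \Lf_x(k)\le r+s,\qquad\Rt_x(k)\le r',\qquad\sigma(x)+r+(r'+s')-k\le\mk_x(k).
\end{equation}
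One should think of $r$ and $r+s$ as the numbers of rightward and leftward jumps across the edge from $x-1$ to $x$. A \emph{path} is a sequence of cells, each leading to the next, and we write $\cc\to\cc'$ if a path joins $\cc$ to $\cc'$. The \emph{rise} of a path is its last row minus its first. Its \emph{gain} is the largest rise of a subpath. We record four properties.

\begin{enumerate}[(P1)]
\item Condition \eqref{eq:step} is preserved by raising $s$ or lowering $s'$. It holds for $(r',s')=(G_x(r+s),s-\sigma(x))$, with $k=\iota_x(r+s)$.
\item It implies $r+r'+s'-1\le k\le r+s+r'$. Hence $s'\le s+1$ and $r+s'-1\le\Lf_x(k)\le r+s$, and so
\[
 G_x(r+s'-1)\le r'\le G_x(r+s+1)+s-s'+1.
\]
\item The \emph{flow line} from $(r_0,s)$ is the sequence of cells $(r_x,s)$ with $r_x=G_x(r_{x-1}+s)$. Subtracting it from all paths gives the layer percolation of the stacks seen from $\iota_x(r_{x-1}+s)$, which has the original law. So translating a starting set by $(r_0,s)$ just adds $s$, in law, to the rows it reaches. Subtracting instead the path described in (P1) shows that the background just lowers these rows by $\sum\sigma(x)$, in law.
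\item Suppose a path from $(r,s)$ to $(r',s')$ has nonnegative witnesses. They form a stable function for $\sigma$ with $r$ particles added at the first site and any number up to $r'+s'$ added at the last. By Lemma~\ref{lem:lap}, at most $r+s$ particles exit on the left when this configuration is stabilized.
\end{enumerate}

The row of a path acts as the velocity of its column.

\begin{lemma}\label{lem:straight}
Let $n^{1.1}\le H\le n^3$ with $n$ large. Outside an event of probability $e^{-n^c}$, every path within steps $0,\ldots,n$ that has some column in $[-10H,10H]$ and all its rows in an interval $[a,b]\subseteq[-H/n,H/n]$ satisfies
\[
 (j-i)a-n^{0.51}\sqrt H\le r_j-r_i\le(j-i)b+n^{0.51}\sqrt H\qquad\text{for $i\le j$.}
\]
\end{lemma}

\begin{proof}
We have $\E e^{\theta(G_x(l)-l)}\le e^{C\theta^2\abs l}$ for $\abs\theta\le c$. Consider the flow lines started at any step from cells with $\abs r\le20H$ and $\abs s\le2H/n$. By the exponential martingale inequality and a union bound, all of them stay within $\frac12n^{0.51}\sqrt H$ of their straight lines. By (P2) and the monotonicity of $G_x$, the sequence $r_j$ stays above any flow line of row $a-1$ that starts below it. Likewise $r_j+s_j-b-1$ stays below any flow line of row $b+2$ that starts above it. These comparisons show first that all columns of the path lie in $[-15H,15H]$, and then they give the claim.
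\end{proof}

Taking $H=n^3$ shows that a path with rows in $[-n^2,n^2]$ and some column in $[-n^3,n^3]$ stays in $\mathfrak B=[-n^4,n^4]^2$. Since rows go up by at most $1$ per step, this applies to every path considered below, and our union bounds over cells run over $\mathfrak B$.

For the zero background, let $X_j(S)$ be the top row reached in $j$ steps from a set $S$. Write $X_j=X_j(\{(0,0)\})\in[0,j]$ and $\mu_j=\E X_j$. A \emph{segment of length $d$} is the set $\ii{0,d}\times\{0\}$. If $i,j\le n$ and $\P(X_j>\mu_j+b)\le n^{-20}$, then for large $n$,
\begin{equation}\label{eq:additive}
 \mu_i+\mu_j\le\mu_{i+j}\le\mu_i+\mu_j+b+1.
\end{equation}
For the first inequality, restart from a top cell at step $i$. For the second, take a union bound over the cell that an optimal path occupies at step $i$.

\begin{prop}\label{prop:conc}
For each $A\ge1$ there is $C_0\ge1$ such that the following holds with $v_n=C_0(\log n)^{-A}$. For all $n\ge2$ and all segments $S$ of length at most $\sqrt{C_0}\,n^{3/2}$,
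\[
 \P\Bigl(\abs{X_n(S)-\E X_n(S)}>y\sqrt{v_nn}\Bigr)\le2e^{-y^2}\qquad\text{for $0\le y\le\log n$.}
\]
\end{prop}

\begin{proof}[Proof of Theorem~\ref{thm:rigid} assuming Proposition~\ref{prop:conc}]
Let $\Delta_n=\sqrt n(\log n)^{-A-1}$. The proposition, applied with a larger exponent, shows that w.o.p.\ $\abs{X_j-\mu_j}\le\Delta_n$ for all $j\le n$. By \eqref{eq:additive}, $\rho_*=\lim\mu_n/n$ exists, and
\[
 0\le\rho_*n-\mu_n\le C\sum_{k\ge0}2^{-k}\Delta_{2^kn}\le C\Delta_n.
\]
So w.o.p.\ $\abs{X_j-\rho_*j}\le C\Delta_n$ for all $j\le n$. By (P3), the corresponding statement for any given background holds w.o.p.\ from all cells of $\mathfrak B$ and all starting steps at once.

Stabilize $\1$ to get $\eta\sim\pi$. The numbers of jumps across the edges form a path for the background $\sigma\equiv1$, and this path lies in $\mathfrak B$ w.o.p. Its rise across an interval $I$ is $\eta(I)-\abs I$. Hence w.o.p.
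\begin{equation}\label{eq:upper}
 \eta(I)\le\rho_*\abs I+C\Delta_n\qquad\text{for all $I$.}
\end{equation}
(A similar union bound over boundary flows appears in \cite{JJM26}.)

Next take $\sigma(x)=\lfloor\rho_*x\rfloor-\lfloor\rho_*(x-1)\rfloor$ and $b=\lceil C'\Delta_n\rceil$. W.o.p., an optimal $n$-step path from $(0,b)$ has rise at least $-C\Delta_n$ and gain at most $C\Delta_n$. Its rows are therefore positive if $C'$ is large. By (P2), its columns and witnesses are nonnegative. By (P4), at most $b$ particles exit on the left when $\sigma$ is stabilized. The same argument applies to the reflection of $\sigma$, so w.o.p.\ at least $\rho_*n-2b-1$ particles remain.

Starting from $\1$, we may walk the particles of $\1-\sigma$ to the sink and then stabilize $\sigma$. This produces a stable function for $\1$, so Lemma~\ref{lem:lap} gives $\eta(\ii{1,n})\ge\rho_*n-2b-1$ w.o.p. Subtracting \eqref{eq:upper} for the two intervals flanking $I$ gives $\eta(I)\ge\rho_*\abs I-C\Delta_n$. Finally, $\rho_*=\rho$ by (Q2).
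\end{proof}

\section{Proof of Proposition~\ref{prop:conc}}\label{sec:conc}

We use strong induction on $n$. In this section $C$ and $c$ are absolute constants, and $n$ exceeds a threshold depending only on $A$. If $v_n\ge n$, the claim follows from Hoeffding's inequality. We choose $C_0$ so that this covers all $n$ below the threshold, and from now on we assume $v_n<n$. Put
\[
 L=\log n,\qquad v=10^Av_n,\qquad w_j=\sqrt{vj},\qquad H=\sqrt v\,n^{1.55}.
\]
Then $L^{-A}\le v\le10^An$ and $v\le C_0$. For $n^{0.1}\le j<n$ and segments of length at most $jw_j$, the inductive hypothesis gives
\begin{equation}\label{eq:ih}
 \P\bigl(\abs{X_j(S)-\E X_j(S)}>yw_j\bigr)\le2e^{-y^2}\qquad\text{for $y\le L/10$.}
\end{equation}
Our goal is to replace $v$ by a small multiple of $v$ at length $n$.

Call an event \emph{negligible} if its probability is at most $e^{-cL^3}$. A polynomial union of negligible events is negligible. By Markov's inequality, a negligible event remains conditionally negligible given any fixed $\sigma$-field, outside a negligible event. The error in Lemma~\ref{lem:straight} is now at most $\sqrt v\,n^{1.3}$, which is $o(mw_m)$ for $m\ge n^{0.89}$. We omit roundings of rows and columns. A \emph{scale} is a power of $2$.

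\subsection{Bounds with logarithmic losses}

Let $\alpha=\max_{j\le n/3}\mu_j/j$ and $\tilde\mu_j=\mu_j-\alpha j$. From now on the background is $\sigma(x)=\lfloor\alpha x\rfloor-\lfloor\alpha(x-1)\rfloor$. We use only that its sum over any interval $I$ is within $1$ of $\alpha\abs I$, a property preserved by reflection. Let $q(y)=y\min(y,L)$.

\begin{lemma}\label{lem:crude}
Let $n^{1/4}\le j\le n$.
\begin{enumerate}[(a)]
\item Outside a negligible event, for every $\cc\in\mathfrak B$, every starting step in $\ii{0,n}$, and every $i\le j$, the top row reached from $\cc$ in $i$ steps is within $L^3w_j$ of the row of $\cc$.
\item If $j<n$ and $S$ is a segment of length at most $jw_j$, then $\abs{\E X_j(S)-\alpha j}\le CLw_j$, and
\[
 \P\bigl(\abs{X_j(S)-\E X_j(S)}>yw_j\bigr)\le Ce^{-cq(y)}\qquad\text{for $y\le L^3$.}
\]
\end{enumerate}
\end{lemma}

\begin{proof}
We first show that $\abs{\tilde\mu_i}\le CLw_j$ for $i\le j$. Suppose $j\le n/6$, and put $b=2Lw_j$. By \eqref{eq:additive} and \eqref{eq:ih}, we have $0\le\mu_{i+i'}-\mu_i-\mu_{i'}\le b$ for $i\le n$ and $i'\le j$. (Lengths below $n^{0.1}\le w_j$ are covered by $X_{i'}\le i'$.) So the function $g(i)=\mu_i-i\mu_j/j$ on $\ii{0,j-1}$ satisfies $\abs{2g(i)-g(2i\bmod j)}\le b$, which forces $\abs g\le b$. By superadditivity, the maximum defining $\alpha$ is attained at some length of at least $n/6$. Cutting this length into pieces of length $j$ and a remainder gives $\mu_j\le\alpha j\le\mu_j+2b$. This proves the claim for $j\le n/6$. For larger $j$, cut into seven pieces.

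Thus for $b'=\lceil CLw_j\rceil$ and $i\le j$, the top row reached from a given cell in $i$ steps differs from the starting row by $b'$ or more with probability at most $2e^{-L^2/100}$. If a path rises by $kb'$, cut it when it first has risen by $b',2b',\ldots$. There are at most $n^{10k}$ choices of the steps and cells of the cuts, and the pieces use disjoint sets of sites. For the opposite deviation, the top row falls by at most $1$ per step, and we may restart from a top cell each time it has fallen by $b'$. In both cases, a deviation of $kb'$ within $j$ steps has probability at most $e^{-ckL^2}+e^{-n^c}$. Union bounds over starting cells now give (a), and together with \eqref{eq:ih} they give (b).
\end{proof}

\subsection{Removing the logarithms}

For scales $m\in[n^{1/4},2n^{0.99}]$, let $S_m$ be the segment of length $mw_m$, and put
\[
 D_m=1+\frac{\max\bigl(-\tilde\mu_m,\ \E X_m(S_m)-\alpha m\bigr)}{w_m},\qquad\bar D_m=\sum_{k\le m}D_k\sqrt{k/m},
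\]
where $k$ runs over scales in the same range. We know that $1\le D_m\le\bar D_m\le CL$.

For a cell $\cc=(r_0,s_0)$ at step $j_0$, the \emph{tube} $T_m(\cc,b)$ consists of the cells $(r,s)$ at steps $j$ with
\[
 \abs{s-s_0}\le bw_m,\qquad\abs{r-r_0-(j-j_0)s_0}\le bmw_m.
\]
For an interval $I$ of $m$ steps, let $Z(I,\cc)$ be the least $z\ge0$ such that for all $b\in[1,n]$, every path over a subinterval of $I$ that stays in $T_m(\cc,b)$ has gain at most $(z+\sqrt b)w_m$. It depends only on the stacks in $I$.

\begin{lemma}\label{lem:gain}
For scales $m\in[n^{0.89},2n^{0.99}]$ and $y\le L^2$,
\[
 \P\bigl(Z(I,\cc)>C(\bar D_m+y)\bigr)\le Ce^{-cq(y)}.
\]
Suppose also that $\cc$ is at the start of $I$, with $\abs{r_0}\le5H$ and $\abs{s_0}\le H/2n$. Outside a negligible event, every path from $\cc$ over $I$ with rise at least $-zw_m$, where $0\le z\le L^3$, satisfies
\begin{equation}\label{eq:confine}
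 \max_j\abs{s_j-s_0}\le2\bigl(Z(I,\cc)+z+1\bigr)w_m.
\end{equation}
\end{lemma}

\begin{proof}
Let $b\le2n$ be a power of $2$, and let $k=2^{-d}m\ge n^{1/4}$. At the start of each of the $2^d$ dyadic subintervals of $I$ of length $k$, cover the tube by boxes of $kw_k$ columns and $w_k$ rows. This takes at most $Cb^28^d$ boxes in all. By (P1), a path from a box may be started on the top edge of the box instead. By Lemma~\ref{lem:crude}(b) and a union bound, outside an event of probability $Ce^{-cq(y)}$, for all $b$ and $d$ no $k$-step path from any of these boxes rises by more than
\[
 \bigl(D_k+y+C(1+d+\log b)\bigr)w_k.
\]
Any subinterval of $I$ is a union of at most two dyadic intervals of each length and at most $4n^{1/4}\le w_m$ further steps. So the gain in $T_m(\cc,b)$ is at most $C(\bar D_m+y+\log b)w_m$. This proves the first claim.

Write the left side of \eqref{eq:confine} as $bw_m$. It is at most $zw_m$ plus the gain, so $b\le2L^3$ by Lemma~\ref{lem:crude}(a). By Lemma~\ref{lem:straight}, the path stays in $T_m(\cc,b+1)$. Hence $b\le z+Z(I,\cc)+\sqrt{b+1}$, and $\sqrt{b+1}\le1+b/2$.
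\end{proof}

For cells $\cc=(r,s)$ and $\cc'=(r',s')$ that are $m$ steps apart, call $\theta=(r'-r)/m$ their \emph{slope}. They have \emph{margin $y$} if $s\ge\theta+yw_m$ and $s'\le\theta-yw_m$.

\begin{lemma}\label{lem:connect}
Let $m\in[n^{0.89},2n^{0.99}]$ be a scale, and let $C\bar D_m\le y\le L^2$. If $\cc$ and $\cc'$ have margin $y$, columns in $[mw_m,4H]$, and slope $\abs\theta\le H/4n$, then $\P(\cc\not\to\cc')\le Ce^{-cq(y)}$.
\end{lemma}

\begin{proof}
By (P1), we may assume $s=\theta+yw_m$ and $s'=\theta-yw_m$. On the $m$ sites between the cells, stabilize the background with $r$ particles added at the first site and $r'+s'$ at the last. If at most $r+s$ particles exit on the left and at most $r'$ on the right, then the odometer witnesses $\cc\to\cc'$.

By Lemmas~\ref{lem:crude} and~\ref{lem:gain}, outside an event of probability $Ce^{-cq(y)}$, an optimal $m$-step path from $\cc$ has all its rows within $yw_m/2$ of $s$. By Lemma~\ref{lem:straight}, its columns satisfy
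\[
 r_j\ge r+j(\theta+yw_m/2)-o(mw_m).
\]
Its rows are $o(mw_m)$. So its witnesses are nonnegative by (P2), and $r_m+s_m\ge r'+s'$. Now (P4) bounds the left exits by $r+s$.

The stabilization uses only the one-sided stacks, whose law is invariant under reflection. The same argument, with $r'+s'$, $r$, and $-s'$ in the roles of $r$, $r'+s'$, and $s$, therefore bounds the right exits by $r'$.
\end{proof}

\begin{lemma}\label{lem:means}
For scales $m\in[n^{0.9},n^{0.98}]$, we have $\bar D_m\le C$.
\end{lemma}

\begin{proof}
Let $K$ be a large power of $2$, to be fixed below. We claim that for $m\in[Kn^{0.89},n^{0.99}]$,
\begin{equation}\label{eq:recursion}
 D_m\le\frac{D_{2m}}{\sqrt2}+\frac{C\bar D_{m/K}}{\sqrt K}+C\log(K\bar D_{2m}).
\end{equation}
Put $m'=m/K$ and $y=C\bar D_{m'}$, and let $m/2\le j\le m$. Place $S_{m'}+(2H,-yw_{m'})$ at step $m'$. By Lemma~\ref{lem:connect}, the cell $(2H,(y+1)w_{m'})$ at step $0$ is joined to any given cell of this set with probability at least $1/2$. By independence, this includes the cell that is best for the following $j$ steps. Comparing medians and using \eqref{eq:ih}, we get
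\[
 \E X_j(S_{m'})-\alpha j\le\tilde\mu_{j+m'}+C\bar D_{m'}w_{m'}+Cw_m.
\]
For $b\ge1$, let $\epsilon_b=C(\bar D_{m'}/\sqrt K+\log(bK))$. Take a box of $bmw_m$ columns and $bw_m$ rows, and cover it by $Cb^2K^2$ boxes of $m'w_{m'}$ columns and $w_{m'}$ rows. By Lemma~\ref{lem:crude}(b), each of the following has probability at least $0.9$:
\begin{enumerate}[(i)]
\item no $j$-step path from the box rises by more than $\tilde\mu_{j+m'}+\epsilon_bw_m$;
\item no $m'$-step path from the box rises by more than $\epsilon_bw_m$.
\end{enumerate}
Since $\tilde\mu_{m+m'}\le0$, statement (i) and \eqref{eq:ih} give $\E X_m(S_m)-\alpha m\le C\epsilon_1w_m$.

Next consider an optimal $2m$-step path from $(0,0)$. By Lemmas~\ref{lem:gain} and~\ref{lem:straight}, with probability at least $0.9$ it stays in a fixed box as above with $b=C\bar D_{2m}$. Cut it at steps $m$ and $m+m'$. Bound the rise of the first piece by \eqref{eq:ih}, that of the second by (ii), and that of the third by (i) with $j=m-m'$. With \eqref{eq:ih} at length $2m$, this yields $\tilde\mu_{2m}\le2\tilde\mu_m+C\epsilon_bw_m$. The two bounds prove \eqref{eq:recursion}.

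Now fix a scale $m_0\in[n^{0.9},n^{0.98}]$, and write $\omega(k,m)=\max(k/m,m/k)^{1/4}$. Choose $m$ to maximize $D_m/\omega(m,m_0)$. The maximum is at least $1$ and $D_m\le CL$, so $m$ is in the range of \eqref{eq:recursion}. For every $k$ we have $D_k\le\omega(k,m)D_m$, and hence $\bar D_k\le C\omega(k,m)D_m$. Therefore
\[
 D_m\le\bigl(2^{-1/4}+CK^{-1/4}\bigr)D_m+C\log(CKD_m).
\]
For a large absolute constant $K$, this gives $D_m\le C$. Then $D_k\le C\omega(k,m_0)$ for all $k$, and so $\bar D_{m_0}\le C$.
\end{proof}

\subsection{A tail lighter than Gaussian}

By using many parallel routes, we can make the constant $c$ in Lemma~\ref{lem:connect} as large as we wish.

\begin{lemma}\label{lem:light}
For every $\Lambda$ there is $y_0$ such that the following holds for each fixed $y\ge y_0$ and all large $n$. Let $m\in[n^{0.91},n^{0.98}]$ be a scale. If $\cc$ and $\cc'$ are $m$ steps apart and have margin $y$, columns in $[H/2,7H/2]$, and slope $\abs\theta\le H/8n$, then $\P(\cc\not\to\cc')\le e^{-\Lambda y^2}$.
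\end{lemma}

\begin{proof}
Put $\cc=(r,s)$ at step $0$, and let $p(z)=z(1-z)/4$. Let $j$ be a large power of $2$, and set
\[
 m'=m/j^2,\qquad y'=y/4j,\qquad d=20y'm'w_{m'}=5ymw_m/j^4.
\]
Choose $J=\lfloor j^3/400\rfloor$ numbers $\delta\in[1/8j,1/4j]$ spaced $50/j^4$ apart. Each of them defines a \emph{guide}, which starts at step $m/j$ in column
\[
 r+\theta m/j+ymw_m\bigl(p(1/j)+\delta\bigr).
\]
For $j\le i<j^2-j$, the guide follows the flow line of row $\theta+yw_mp'((i+\frac12)/j^2)$ from step $im'$ to step $(i+1)m'$. Its \emph{checkpoint} at step $im'$, for $j\le i\le j^2-j$, is the cell $d$ columns to its right in row $\theta+yw_mp'(i/j^2)$. The guides start $10d$ apart. By the proof of Lemma~\ref{lem:straight}, outside a negligible event they stay within $o(d)$ of parallel deterministic curves.

Subtract the guide as in (P3). Consecutive checkpoints become $(d,y'w_{m'})$ and $(d,-y'w_{m'})$. By Lemmas~\ref{lem:gain}--\ref{lem:means}, outside an event of probability $Ce^{-cy'^2}$ they are joined by a path with rows in $[-8y'w_{m'},8y'w_{m'}]$. Its columns then lie in $[d/2,3d/2]$, and its witnesses lie in $[0,4d]$ by (P2). Call the guide \emph{open} if all its pairs of consecutive checkpoints are joined with witnesses in $[0,4d]$.

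At each site, this event depends only on the $4d$ jumps that follow the position from which the guide views the stack, and on the accompanying marks. These positions are stopping times for the stack, and they are more than $4d$ apart as long as the guides are $5d$ apart. So, outside a negligible event, these portions of the stacks agree with independent copies. The probability that no guide is open is thus at most $(Cj^2e^{-cy^2/j^2})^J+e^{-cL^3}$.

Take the first open guide. The slope from $\cc$ to its first checkpoint is $\theta+yw_m(\frac14+j\delta+O(1/j))$. This pair of cells therefore has margin $y\sqrt j/10$ at scale $m/j$. The same is true of its last checkpoint and $\cc'$. These two connections use sites not yet examined, so by Lemma~\ref{lem:connect} they fail with probability at most $Ce^{-cjy^2}$. Choose $j$ large in terms of $\Lambda$, and then $y_0$ large in terms of $j$.
\end{proof}

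\subsection{The martingale}

Translate the segment $S$ of Proposition~\ref{prop:conc} so that it starts at $(2H,0)$. Its length is at most $\sqrt v\,L^{A/2}n^{3/2}=o(H)$. Let $X$ be the top row it reaches at step $n$. By (P3), $X$ has the law of $X_n(S)$ minus a constant. Let $\F_t$ be generated by the stacks at sites $1,\ldots,t$, and let $M_t=\E[X\mid\F_t]$.

Changing one stack can change $X$ by a great deal, so we represent $M_t$ by a less sensitive variable. A \emph{broken path at $t$} consists of a path from $S$ to a cell $(r,s)$ at step $t$, and a path from a cell $(r,\tilde s)$ at step $t$ to a nonnegative row at step $n$. Its \emph{value} is $s-\tilde s$. Let $Y_t\in[-n,n]$ be the largest value.

We have $X\ge k$ if and only if some $(r,s)$ reached at step $t$ goes on to a row at least $k$. We have $Y_t\ge k$ if and only if, for some such $(r,s)$, the cell $(r,s-k)$ goes on to a row at least $0$. By (P3), these events have the same probability given $\F_t$. Hence
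\begin{equation}\label{eq:dual}
 M_t=\E[Y_t\mid\F_t]\qquad\text{for $0<t<n$.}
\end{equation}

We compare $Y_t$ with a variable that ignores the $2m$ sites around $t$. Call a cell \emph{central} if $\abs{r-2H}\le H$ and $\abs s\le L^4w_n$. Let $m\le t\le n-m$. Consider central cells $\cc'=(r',s')$ at step $t-m$ and $\cc''=(r'',s'')$ at step $t+m$, where $\cc'$ is reached from $S$, $\cc''$ goes on to a nonnegative row, and $\bar\theta=(r''-r')/2m$ satisfies $\abs{\bar\theta}\le L^4w_n$. Define
\[
 Y^0_{t,m}=\max_{\cc',\cc''}2\min(s'-\bar\theta,\ \bar\theta-s''),
\]
or $Y^0_{t,m}=-n$ if there is no such pair. Let $V_{t,m}=(Y_t-Y^0_{t,m})/w_m$. Since $Y^0_{t,m}$ does not depend on the sites $t-m+1,\ldots,t+m$, equation \eqref{eq:dual} gives
\begin{equation}\label{eq:increment}
 (M_t-M_{t-m})/w_m=\E[V_{t,m}\mid\F_t]-\E[V_{t,m}\mid\F_{t-m}].
\end{equation}
Let $\mathcal D$ be the set of scales in $[n^{0.92},n^{0.96}]$.

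\begin{lemma}\label{lem:V}
Let $m\in[n^{0.91},n^{0.98}]$ be a scale, and let $m\le t\le n-m$.
\begin{enumerate}[(a)]
\item For $y\le L^2$, we have $\P(V_{t,m}<-5y\mid\F_{t-m})\le Ce^{-cq(y)}$. For $\Lambda$ and $y$ as in Lemma~\ref{lem:light}, this probability is at most $2e^{-\Lambda y^2}$.
\item Outside a negligible event, $\abs{M_t-M_{t-m}}\le L^4w_m$.
\item If $t_0+n^{0.96}\le t\le n-n^{0.96}$, then outside a negligible event,
\[
 \sum_{k\in\mathcal D}\E\bigl[(V_{t,k})_+^2\mid\F_{t_0}\bigr]\le CL.
\]
\end{enumerate}
\end{lemma}

\begin{proof}
For (a), condition on all stacks other than the $2m$ around $t$, and take an optimal pair $\cc',\cc''$. Put
\[
 \theta_1=\bar\theta+\tfrac12Y^0_{t,m}-yw_m,\qquad\theta_2=\bar\theta-\tfrac12Y^0_{t,m}+yw_m,\qquad r=r'+m\theta_1=r''-m\theta_2.
\]
The cells $\cc'$ and $(r,\theta_1-yw_m)$ have margin $y$, and so do $(r,\theta_2+yw_m)$ and $\cc''$. If both pairs are joined, we obtain a broken path of value $Y^0_{t,m}-4yw_m$. Apply Lemmas~\ref{lem:connect}--\ref{lem:light}.

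We now bound $V_{t,m}$ from above, working outside a negligible event. Fix one optimal broken path, to be used for all $m$. By Lemma~\ref{lem:crude}(a), we have $Y_t\ge-2L^3w_n$, $s\le L^3w_n$, and $\tilde s\ge-L^3w_n$. So all its rows are at most $4L^3w_n$ in absolute value. By Lemma~\ref{lem:straight}, its cells $\cc'$ and $\cc''$ at steps $t\mp m$ are eligible in the definition of $Y^0_{t,m}$. Let $\theta_1$ and $\theta_2$ now denote its slopes over the $m$ steps before and after $t$, and put
\[
 \gamma_1=\theta_1-s',\qquad\beta_1=s-\theta_1,\qquad\beta_2=\theta_2-\tilde s,\qquad\gamma_2=s''-\theta_2.
\]
Then $Y_t=\theta_1-\theta_2+\beta_1+\beta_2$ and $Y^0_{t,m}\ge\theta_1-\theta_2-2\max(\gamma_1,\gamma_2)$. Thus
\begin{equation}\label{eq:Vupper}
 Y_t-Y^0_{t,m}\le2\max(\gamma_1,\gamma_2)+\beta_1+\beta_2.
\end{equation}
For scales $k\ge n^{0.9}$, set
\[
 Z_k=Z\bigl((t-2k,t-k],(r,s)\bigr)+Z\bigl((t+k,t+2k],(r,\tilde s)\bigr),\qquad W=w_m+\sum_{k<m}Z_kw_k.
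\]

Consider the piece of the path from a step $j\in[t-m,t]$ to step $t$. Let $G$ be its gain, and let $\Delta$ be the largest distance of its rows from $s$. Over $(t-2k,t-k]$ it lies in $T_k((r,s),1+2\Delta/w_k)$. Over its last $2n^{0.9}$ steps it gains at most $w_m$, by Lemma~\ref{lem:crude}(a). Hence
\[
 G\le W+\sum_{k<m}w_k\sqrt{1+2\Delta/w_k}\le CW+\Delta/4.
\]
Since $\Delta\le G+(s_j-s)_+$, it follows that $G\le CW+(s_j-s)_+/3$.

When $s_j\le s$, this gives $s-s_j\le CW$. So all rows over these $m$ steps are at least $s-CW$, and $\beta_1\le CW$ by Lemma~\ref{lem:straight}. Taking $j=t-m$ gives in the same way
\[
 \gamma_1\le CW+(s'-s)_+/3=CW+(-\gamma_1-\beta_1)_+/3.
\]
Whether or not $\gamma_1$ is positive, we conclude that $2\gamma_1+\beta_1\le CW$. Reversing the order of the steps and negating the rows gives the same bounds on $\beta_2$ and $2\gamma_2+\beta_2$. By \eqref{eq:Vupper},
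\begin{equation}\label{eq:VZ}
 V_{t,m}\le C+C\sum_{k<m}Z_k\sqrt{k/m}.
\end{equation}

By Lemmas~\ref{lem:gain} and~\ref{lem:means} and a union bound over $(r,s,\tilde s)$, all the $Z_k$ are at most $CL^2$ outside a negligible event. Together with (a), this gives $\abs{V_{t,m}}\le CL^2$ outside a negligible event. Since $\abs{V_{t,m}}\le n^2$ always, (b) follows from \eqref{eq:increment}.

For (c), \eqref{eq:VZ} and the Cauchy--Schwarz inequality bound $\sum_{m\in\mathcal D}(V_{t,m})_+^2$ by $CL+C\sum_kZ_k^2$. For a fixed triple $(r,s,\tilde s)$, the $Z_k$ depend on disjoint sets of sites, all beyond $t_0$. They satisfy $\E\exp(c\min(Z_k,L)^2)\le C$. There are at most $2L$ scales and $n^C$ triples, so Jensen's inequality gives
\[
 \E\max_{r,s,\tilde s}\sum_k\min(Z_k,L)^2\le c^{-1}\log\bigl(n^CC^{2L}\bigr)\le CL.
\]
The truncation may be removed, because $Z_k\le n$ and $\P(Z_k>L)\le Ce^{-cL^2}$.
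\end{proof}

\subsection{Reducing the variance}

We use the following form of the martingale central limit theorem.

\begin{lemma}\label{lem:mclt}
For each $y$ there is $\delta>0$ with the following property. Let $d_1,\ldots,d_K$ be square-integrable martingale differences whose conditional variances sum to $Q$. If $\P(Q<1)<\delta$ and $\sum_p\E[d_p^2;\abs{d_p}>\delta]<\delta$, then
\[
 \E\Bigl(-\sum_pd_p-y\Bigr)_+\ge\tfrac12\E(\mathcal N-y)_+.
\]
\end{lemma}

\begin{proof}
Take a sequence of such martingales with $\delta\to0$. Stop each when the sum of its conditional variances first reaches $1$. The stopped sums converge in law to $\mathcal N$ \cite[Corollary~3.1]{HH80}. By Jensen's inequality, stopping can only lower the left side. Conclude by Fatou's lemma.
\end{proof}

\begin{lemma}\label{lem:variance}
Fix $\epsilon\in(0,1)$, and let $n_1$ be the scale in $[n^{0.97},2n^{0.97})$. If $n$ is large and $t_0+2n_1\le n$, then outside a negligible event,
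\[
 \E\bigl[(M_{t_0+n_1}-M_{t_0})^2\mid\F_{t_0}\bigr]\le C\epsilon vn_1.
\]
\end{lemma}

\begin{proof}
Work conditionally on $\F_{t_0}$, outside a negligible event. Freeze $M_i$ and $\F_i$ for $i\le t_0$ and for $i\ge t_0+n_1$. For $i\in\ZZ$, put
\[
 \chi_m(i)=\E\bigl[(M_{i+m}-M_i)^2\mid\F_i\bigr]/w_m^2,
\]
and write $\langle\,\cdot\,\rangle=n_1^{-1}\sum_i\E[\,\cdot\mid\F_{t_0}]$. By orthogonality of increments, $\langle\chi_m\rangle=\bar\chi$ for every $m$, where $\bar\chi vn_1$ is the variance that we want to bound.

Let $K$ be the scale in $[L^{10},2L^{10})$, and let $m\in\mathcal D$. By Lemma~\ref{lem:V}(b), $\chi_m$ and $\chi_{m/K}$ are at most $2L^8$ outside a negligible event. We have $\chi_m(i)=\E[Q\mid\F_i]$, where
\[
 Q=\frac1K\sum_{p=0}^{K-1}\chi_{m/K}(i+pm/K).
\]
Call $i$ \emph{interior} if $t=i+m$ lies in $[t_0+n^{0.96},t_0+n_1]$. The other indices contribute $o(1)$ to $\langle\chi_m\rangle$. For interior $i$, put $\Gamma=\E[(V_{t,m})_+\mid\F_i]$. We claim that for some $\delta=\delta(\epsilon)>0$, outside a negligible event,
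\begin{equation}\label{eq:porous}
 \P\bigl(Q<\epsilon(1+\Gamma)^2\mid\F_i\bigr)\ge\delta.
\end{equation}

To see this, let $\Sigma=(M_t-M_i)/\bigl(\sqrt\epsilon(1+\Gamma)w_m\bigr)$, and let $V_-$ be the negative part of $V_{t,m}$. For $y\ge\epsilon^{-1/2}$, equation \eqref{eq:increment} and Jensen's inequality give
\[
 \E\bigl[(-\Sigma-y)_+\mid\F_i\bigr]\le\epsilon^{-1/2}\,\E\bigl[(V_--y\sqrt\epsilon)_+\mid\F_i\bigr].
\]
By Lemma~\ref{lem:V}(a) with $\Lambda=50/\epsilon$ and the Cauchy--Schwarz inequality, the right side is at most $C\epsilon^{-1/2}e^{-y^2}$ for large fixed $y$. Fix $y=y(\epsilon)$ so that this is less than $\frac12\E(\mathcal N-y)_+$, and take $\delta$ from Lemma~\ref{lem:mclt}. Now $\Sigma$ is a sum of $K$ martingale differences whose conditional variances sum to $Q/(\epsilon(1+\Gamma)^2)$. By Lemma~\ref{lem:V}(b), each difference is at most $\epsilon^{-1/2}/L$ in absolute value outside a negligible event. So the second hypothesis of Lemma~\ref{lem:mclt} holds, while its conclusion fails. Its first hypothesis must fail, and this is \eqref{eq:porous}.

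Next we show that $Q$ can be far below its mean at only a few scales. Let $\psi(z)=(1+z)\log(1+z)$ and $\Psi_m=\langle\psi(\chi_m)\rangle$. At all the scales in use,
\begin{equation}\label{eq:entropy}
 0\le\Psi_m\le C\bar\chi\log L+1.
\end{equation}
For $z,z'\ge0$ we have $\psi(z')-\psi(z)-\psi'(z)(z'-z)\ge(z-z')_+^2/(2(1+z))$. Apply this with $z=\chi_m(i)$ and $z'=\chi_{m/K}(i+pm/K)$, average over $p$, and sum over $i$. The linear term has mean zero, so
\[
 \Psi_{m/K}-\Psi_m\ge\Bigl\langle\frac{(\chi_m-Q)_+^2}{2(1+\chi_m)}\Bigr\rangle.
\]
If $i$ is interior and $\chi_m(i)\ge2\epsilon(1+\Gamma)^2$, then by \eqref{eq:porous} the fraction has mean at least $\delta\epsilon\chi_m(i)/16$ given $\F_i$. Therefore
\[
 \bar\chi\le2\epsilon\bigl\langle(1+\Gamma)^2\1\{i\text{ interior}\}\bigr\rangle+\frac{16}{\delta\epsilon}\bigl(\Psi_{m/K}-\Psi_m\bigr)+o(1).
\]
Average this over $m\in\mathcal D$, a set of at least $cL$ scales. By Lemma~\ref{lem:V}(c), applied for each $t$, the first term averages to at most $C\epsilon$. The second telescopes, leaving at most $\log_2K$ positive terms, each bounded by \eqref{eq:entropy}. Thus
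\[
 \bar\chi\le C\epsilon+\frac{C(\log L)^2}{\delta\epsilon L}(\bar\chi+1)+o(1),
\]
and so $\bar\chi\le C\epsilon$ for large $n$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:conc}]
Let $t_1$ be the multiple of $n_1$ in $(n-2n_1,n-n_1]$. By Lemma~\ref{lem:crude}(a), outside a negligible event $X$ is within $2L^3w_{n_1}$ of the top row at step $t_1$. Hence $\abs{X-M_{t_1}}\le L^4w_{n_1}=o(\sqrt{v_nn})$ outside a negligible event.

Write $M_{t_1}-M_0$ as a sum of increments over $n_1$ steps. Truncate each at $L^4w_{n_1}$ and recenter it. By Lemma~\ref{lem:V}(b), this changes the sum by at most $1$ outside a negligible event. By Lemma~\ref{lem:variance}, the conditional variances sum to at most $C\epsilon vn$ outside a negligible event. For $1/2\le y\le L$, Freedman's inequality \cite{Fre75} gives
\[
 \P\bigl(\abs{X-\E X}>y\sqrt{v_nn}\bigr)\le2\exp\biggl(-\frac{cy^2v_nn}{\epsilon vn+y\sqrt{v_nn}\,L^4w_{n_1}}\biggr)+e^{-cL^3}.
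\]
Take $\epsilon$ to be a small multiple of $10^{-A}$. For large $n$, the right side is then at most $2e^{-2y^2}+e^{-cL^3}\le2e^{-y^2}$. For $y<1/2$ there is nothing to prove. Every requirement that $n$ be large depended only on $A$, and not on $C_0$, so the induction is complete.
\end{proof}

\end{document}
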